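\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{remark}[theorem]{\bf Remark}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newcommand{\pf}{{\em Proof}. }
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\GCD}{\operatorname{GCD}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Brill-Noether loci in arbitrary rank]
{On the non-emptiness of Brill-Noether loci in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

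\begin{abstract}
Let $C$ be any smooth projective curve of genus $g\ge2$. The theorem of Kempf, Kleiman and Laksov says that line bundles of degree $d$ with $k$ sections exist on $C$ whenever the Brill-Noether number is non-negative. We prove the same statement for semistable bundles of every rank $n$, provided that $k/n$ and its Serre dual exceed an absolute constant. In large genus, this covers all $n$ and $k$ for a fixed positive proportion of the special slopes. When $n$ and $d$ are coprime, we obtain stable bundles and stable coherent systems, and we show that the Brill-Noether class has positive degree. There are parallel results for fixed determinant. The proof combines Witten's intersection formula with estimates, uniform in the rank, on the location of zeros of polynomials.
\end{abstract}
\maketitle

\section{Introduction}\label{section:intro}

Let $C$ be a smooth projective curve of genus $g\ge2$ and let $M(n,d)$ be the moduli space of stable bundles of rank $n$ and degree $d$ on $C$. The Brill-Noether locus $B(n,d,k)\subset M(n,d)$ consists of the bundles with $h^0\ge k$. We write
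$$
\chi=d-n(g-1),\qquad k'=k-\chi,\qquad \beta(n,d,k)=n^2(g-1)+1-kk',
$$
so that $\beta$ is the expected dimension when $k,k'\ge1$. Any $k$-dimensional space of sections of a stable bundle defines a point of $G_0(n,d,k)$, the moduli space of coherent systems which are $\alpha$-stable for small $\alpha>0$.

For $n=1$, the locus is non-empty on every curve as soon as $\beta\ge0$ \cite{K,KL}. The basic existence problem of the higher rank theory is to decide how far this remains true (see \cite{BGN,N1,N2}).

Some restriction is certainly needed. For $0<k\le n$ and $n\ge2$, Bradlow, Garc\'{\i}a-Prada, Mercat, Mu\~noz and Newstead \cite[Theorem A]{BGMMN} determined exactly when $\alpha$-stable coherent systems exist, extending \cite{BGN}. Their conditions include $k\le n+\frac1g(d-n)$ and are stronger than $\beta\ge0$.

For $k>n$, the main general theorem is due to Teixidor i Bigas \cite{T1,T2} and Mercat \cite{M}. Apart from boundary cases, its hypothesis is
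\begin{equation}\label{eq:tm}
\lceil k/n\rceil\,\lceil k'/n\rceil\le g-1 .
\end{equation}
Further regions are constructed in \cite{BMNO,BN}. The rounding in (\ref{eq:tm}) reflects the use of line bundles as building blocks. It typically costs an amount of order $(k+k')/n$ in the genus, which is at least of order $\sqrt g$ when $\beta$ is near $0$.

The method of \cite{K,KL} is to show that the Porteous class of the locus is non-zero, and it involves no such loss. In rank $2$ it has been carried out under additional hypotheses by Lange, Newstead, Strehl and Zhang \cite{LNS,LNZ}. In general the complexity of $H^*(M(n,d))$ has been an obstacle (see \cite[section 3]{N1}). Here we carry it out in all ranks at once. By an {\em absolute constant} we mean one which is independent of $C$, $g$, $n$, $d$ and $k$.

\medskip
\noindent{\bf Theorem A [Corollary \ref{cor:main}]}
{\it There is an absolute constant $\lambda_0$ with the following property. Suppose that
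$$
\beta(n,d,k)\ge0\qquad\mbox{and}\qquad\min\{k,k'\}\ge\lambda_0n .
$$
Then every curve of genus $g$ carries a semistable bundle of rank $n$ and degree $d$ with $h^0\ge k$. If $\GCD(n,d)=1$, then $B(n,d,k)$ and $G_0(n,d,k)$ are non-empty.}
\medskip

In the Brill-Noether map of \cite{BGN}, with coordinates $\mu=d/n$ and $\lambda=k/n$, the expected boundary is the curve $\lambda(\lambda-\mu+g-1)=g-1$. On the half $\mu\le g-1$ it rises to height $\sqrt{g-1}$. Theorem A says that, above a fixed height, every rational point on or under this curve is realised by a semistable bundle, in every rank for which $n\mu$ and $n\lambda$ are integers. We can also place the hypothesis on the slope alone.

\medskip
\noindent{\bf Theorem B [Corollary \ref{cor:main}]}
{\it There are absolute constants $g_0$ and $\epsilon_0>0$ such that, if
$$
g\ge g_0\qquad\mbox{and}\qquad\left|\frac dn-(g-1)\right|\le\epsilon_0(g-1),
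$$
then the conclusions of Theorem A hold for every $k\ge1$ with $\beta(n,d,k)\ge0$.}
\medskip

Both results come from a positivity statement, which also holds when the determinant is fixed.

\medskip
\noindent{\bf Theorem C [Theorem \ref{th:main} and Corollary \ref{cor:main}]}
{\it Assume the hypotheses of Theorem A or Theorem B, with $n\ge2$ and $k'\ge1$.
\begin{itemize}
\item[(a)] If $\GCD(n,d)=1$, the Porteous class of $B(n,d,k)$ has positive degree with respect to the determinant polarisation of $M(n,d)$.
\item[(b)] If $kk'\le(n^2-1)(g-1)$, the semistable bundle can be chosen to have any prescribed determinant of degree $d$.
\end{itemize}}
\medskip

The constants are effective, but we have not tried to make them small. We do not settle the case in which $\min\{k,k'\}<\lambda_0n$ and the slope is far from $g-1$. When $\GCD(n,d)>1$, we obtain semistability but not stability.

The paper is arranged as follows. In section \ref{section:class} we write the Porteous class as a polynomial $\tau$ in certain classes $p_j$ and recall Witten's formula for $F=\int\exp(\sum w_jp_j)$. This formula is a sum over the representations of $SU(n)$, which diverges in the degrees that concern us. Sections \ref{section:bernoulli} and \ref{section:dominant} show that its first term nevertheless dominates, uniformly in $n$. In section \ref{section:zeros} we deduce that $F$ has no zeros in a certain polydisc, and we prove a similar statement for $\tau$. In section \ref{section:nonempty} the two statements are combined by the contraction method of Lee-Yang theory \cite{A,R}.

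We work over $\CC$ and suppose from now on that $n\ge2$. We write
$$
\gamma=g-1,\quad\iota=\sqrt{-1},\quad\ee(z)=e^{2\pi\iota z},\quad\Delta(y)=\prod_{i<l}(y_i-y_l).
$$
For a vector $y$, we put $\|y\|=\sum|y_i|$ and $\diam y=\max|y_i-y_l|$. We write $f[x,y]=(f(x)-f(y))/(x-y)$, with $f[x,x]=f'(x)$. The letter $c$ denotes a positive absolute constant which may change from line to line.

\section{The Brill-Noether class and Witten's formula}\label{section:class}

We treat varying and fixed determinant together, putting respectively
$$
(N,\varepsilon)=(n^2\gamma+1,\,-1)\qquad\mbox{or}\qquad(N,\varepsilon)=((n^2-1)\gamma,\,\gamma).
$$
Fix a point $o\in C$. If $\GCD(n,d)=1$, let $X$ be the corresponding moduli space of stable bundles, of dimension $N$, and let $\int$ denote integration over $X$.

If $\GCD(n,d)>1$, let $X$ be the moduli space of stable parabolic bundles with a full flag at $o$ and generic weights very close to one another. The underlying bundles are then semistable. In this case $\int$ denotes integration against $\Delta(x)$, where the $x_i$ are the first Chern classes of the successive quotients of the flag.

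In both cases $X$ is smooth and projective, there is a universal bundle $\cE$ on $X\times C$, and $\int$ vanishes outside degree $2N$. Let $\cP$ be the class $-R\pi_{X*}\cE$, twisted formally by $(\det\cE_o)^{-1/n}$, and put
$$
p_j=j!\,\mathrm{ch}_j(\cP)\in H^{2j}(X,\QQ).
$$
When $\GCD(n,d)=1$, $p_1$ is a positive multiple of the determinant polarisation.

For $k,k'\ge1$, define a polynomial $\tau(p_1,p_2,\ldots)$ by
\begin{equation}\label{eq:tau}
\sum_ic_iz^i=\exp\Big(\sum_{j\ge1}\frac{(-1)^{j-1}}jp_jz^j\Big),\qquad
\tau=\det(c_{k'+l-i})_{0\le i,l<k}.
\end{equation}
It is homogeneous of weight $kk'$ when $p_j$ has weight $j$.

\begin{lemma}\label{lemma:porteous}
If $\tau(p_1,p_2,\ldots)\ne0$ in $H^*(X,\QQ)$, then some bundle parametrised by $X$ has $h^0\ge k$.
\end{lemma}

\pf Suppose not. By Porteous' formula \cite[Chapter II]{ACGH}, $\tau$ vanishes on $-R\pi_{X*}\cE\otimes(\det\cE_o)^t$ for every integer $t$. The resulting class is polynomial in $t$, so it also vanishes for $t=-1/n$. \qed
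\medskip

For $\theta\in\RR^n$ with $\sum\theta_i=d$, consider the multiple Bernoulli series
$$
Z(\theta)=\sum_m\ee(\theta\cdot m)\,\Delta(m)^{-2\gamma},
$$
where $m$ runs over the $n$-tuples of distinct integers modulo simultaneous translation. A {\em chamber} is a connected component of the set where no proper non-empty partial sum of the $\theta_i$ is an integer. On each chamber $Z$ is a polynomial \cite{Sz}.

Let $D=(2\pi\iota)^{-1}\partial/\partial\theta$ and $\zeta=(d/n,\ldots,d/n)$. Given a chamber whose closure contains $\zeta$, and a translation invariant power series $u(y_1,\ldots,y_n)$, we put
$$
\cR[u]=\lim_{\theta\to\zeta}u(D)Z(\theta),
$$
the limit being taken inside the chamber. If $\GCD(n,d)=1$, then $\zeta$ itself lies in a chamber. Otherwise we use the chamber determined by the parabolic weights.

The following formula is due to Witten \cite{W}. It was proved by Jeffrey and Kirwan \cite{JK} in the coprime case and by Meinrenken \cite{Me} in the presence of marked points (see also \cite{TW}).

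\begin{theorem}\label{th:witten}
Let $W(x)=x+\sum_{j\ge2}w_jx^j$ be a polynomial. Define power series $x_i(y)$, vanishing at $0$, by
\begin{equation}\label{eq:xy}
W(x_i)-W(x_l)=2\pi\iota(y_i-y_l),\qquad\sum_ix_i=0,
\end{equation}
and put
$$
u_W=\prod_{i,l=1}^nW[x_i,x_l]^{\gamma}\cdot
\Big(\frac1n\sum_i\frac1{W'(x_i)}\Big)^{\varepsilon}\cdot
\exp\Big(-\frac\chi n\sum_iW(x_i)\Big).
$$
Then, for some $\kappa\ne0$ independent of $W$,
$$
F(w):=\int\exp\Big(p_1+\sum_{j\ge2}w_jp_j\Big)=\kappa\,\cR[u_W].
$$
\end{theorem}

\begin{remark}
{\em To compare this with the references, let $\widetilde W$ be a primitive of $W$. For fixed determinant, Grothendieck-Riemann-Roch expresses $p_1+\sum w_jp_j$ as the integral over $C$ of the characteristic class $-\mathrm{tr}\,\widetilde W$, plus the class $-\frac\chi n\mathrm{tr}\,W$ at $o$. The second class gives the last factor of $u_W$. The other factors form the $\gamma$-th power of the Hessian of $\mathrm{tr}\,\widetilde W$ on $\mathfrak{sl}_n$.

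For varying determinant, one pulls back to the product of the fixed determinant space with the Jacobian. The Gaussian integral over the odd classes then multiplies $u_W$ by the $g$-th power of the ratio of the Hessians on $\mathfrak{gl}_n$ and $\mathfrak{sl}_n$. This lowers $\varepsilon$ by $g$.

As a check, for $n=g=2$ and fixed odd determinant, the formula gives $\int p_3=-5\int p_1^3$. The classical intersection numbers give $\int p_3=-\frac52$ and $\int p_1^3=\frac12$.}
\end{remark}

\section{Derivatives of Bernoulli series}\label{section:bernoulli}

Formally $\cR[u]=\sum\ee(\zeta\cdot m)u(m)\Delta(m)^{-2\gamma}$. This series may diverge once $\deg u$ is about $2\gamma n$, whereas degrees up to about $\gamma n^2$ contribute to $\cR$. The next lemma controls the sum over $j$ of the variables while the others are kept fixed. What matters is that the loss is exponential in $\gamma jn$, rather than in $\gamma n^2$. The decomposition in the proof is related to the wall-crossing formulae of \cite{BV}.

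\begin{lemma}\label{lemma:bernoulli}
Let $1\le j<n\le\rho$, let $I\subset[-\rho,\rho]$ be a set of integers and let $a_1,\ldots,a_{n-j}\in I$. Put
$$
\phi(z)=\prod_l(z-a_l)^{-2\gamma},\qquad
H=5\rho^{1-2\gamma(n-j)}+\sum_{z\in\ZZ\setminus I}\phi(z),
$$
and
$$
S(\theta)=\sum_m\ee(\theta\cdot m)\,\Delta(m)^{-2\gamma}\prod_{i=1}^j\phi(m_i),
$$
where $m$ runs over the $j$-tuples of distinct integers outside $I$. Suppose that no non-empty partial sum of the coordinates of $\theta\in\RR^j$ is an integer. Then $S$ is analytic near $\theta$ and, for every polynomial $P$,
$$
|P(D)S(\theta)|\le c^{\gamma jn}H^jn^{-\gamma j(j-1)}\max_{|y_i|\le14\rho}|P(y)|.
$$
\end{lemma}

\pf Let $f(y)=\Delta(y)^{-2\gamma}\prod\phi(y_i)$, with the convention that $f(y)=0$ if two coordinates are equal or some coordinate lies in $I$. Put $y_0=0$ and fix $0<\sigma\le1$.

\subsubsection*{Step 1: a formula for the continuation}
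Consider the relatively open faces $\cF$ of the arrangement $y_i=y_l$ $(0\le i<l\le j)$ in $\RR^j$. They correspond to the ordered partitions of $\{0,\ldots,j\}$ into blocks. We choose a point $v_\cF\in\cF$ as follows. If the blocks above the block of $0$ have sizes $s_1,s_2,\ldots$, counted upwards, we give the $r$-th of them the height $\sigma(\rho+s_1+\cdots+s_r)$. The blocks below are treated symmetrically. All heights have modulus at most $2\sigma\rho$.

On $\RR^j+\iota v_\cF$ consider the distribution
$$
\nu_\cF=\sum_{\xi\in\theta+\ZZ^j,\ \xi|_\cF\ge0}\ee(\xi\cdot y)\,dy .
$$
The closure of $\cF$ is generated by part of a basis of $\ZZ^j$, and the coordinates of $v_\cF$ along these generators are at least $\sigma$. In such a basis the sum is a product of convergent geometric series and Dirac combs. Thus $\nu_\cF$ is a measure, supported where $y_i-y_l\in\ZZ$ for all $i,l$ in the same block. The measure $|\nu_\cF|$ is $\ZZ^j$-periodic, with mass at most $(2/\sigma)^j$ on a fundamental domain. For $t\in\RR^j$, put
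$$
\widetilde S(t)=\sum_\cF(-1)^{\dim\cF}\int\ee(t\cdot y)f(y)\,d\nu_\cF .
$$
These integrals converge absolutely (see Step 2). We claim that
\begin{itemize}
\item[(a)] $\widetilde S(t)=\int\ee(t\cdot y)\,d\mu(y)$ for some finite complex measure $\mu$ on the polydisc $|y_i|\le2\rho$;
\item[(b)] $\widetilde S(t)=S(\theta+t)$ for small $t$.
\end{itemize}
It will follow that $\widetilde S$ extends to an entire function which is independent of $\sigma$.

It suffices to prove (a) and (b) as identities of distributions in $t$. We may therefore replace $\ee(t\cdot y)$ by the Fourier transform $\psi(y)$ of a compactly supported test function.

On the support of each $\nu_\cF$, every difference $y_l-y_i$ is an integer or has imaginary part of modulus at least $\sigma$. For such a number $z$, the integral
$$
\frac1{2\pi\iota}\oint\frac{\phi(\eta)}{z-\eta}\,d\eta
$$
over small circles around the points of $I$ equals $\phi(z)$ if $z\notin I$, and $0$ if $z\in I$. The same holds for $z^{-2\gamma}$, with $\{0\}$ in place of $I$. So $f$, with our convention, is a superposition of functions
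$$
\prod_{0\le i<l\le j}(y_l-y_i-\eta_{il})^{-1}.
$$
For the radii attached to the different pairs $(i,l)$ we take distinct powers of $1/3$ with sum less than $\sigma/2$. Then the signed sum of the linear factors around any cycle is a non-zero constant. By partial fractions, $f$ is a superposition of functions $\prod_e(Y_e-\eta_e)^{-1}$, where $e$ runs over the edges of a spanning tree on $\{0,\ldots,j\}$ and $Y_e$ is the corresponding difference. We are reduced to proving (a) and (b) for such a function. Here $\eta_e\notin\ZZ$, and by continuity we may assume that $\eta_e\notin\RR$.

The $Y_e$ are unimodular coordinates. Write $\xi\cdot y=\sum\xi_eY_e$, and similarly for $\theta$; by hypothesis $\xi_e\notin\ZZ$. For fixed $\xi$, Cauchy's theorem shows that the integral over $\RR^j+\iota v_\cF$ depends only on the signs $(+,0,-)$ of the $Y_e(v_\cF)$. The coefficient of this integral is $(-1)^{\dim\cF}$ if $\xi|_\cF\ge0$, and $0$ otherwise. This is the compactly supported Euler characteristic of $\cF\cap\{\xi\ge0\}$, which is additive under subdivision. We may therefore replace the faces $\cF$ by the faces of the coarser arrangement $Y_e=0$. The contribution of $\xi$ becomes the integral of $\ee(\xi\cdot y)\psi(y)\prod(Y_e-\eta_e)^{-1}$ over the product of the contours
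\begin{equation}\label{eq:contours}
\RR-(\RR+\iota\sigma\sgn\xi_e).
\end{equation}
It vanishes unless $\sgn\xi_e=\sgn\im\eta_e$ for all $e$. Taking residues and summing over $\xi$, we obtain
$$
\psi(y^*)\prod_e\frac{2\pi\iota\,\ee(\{\theta_e\}\eta_e)}{1-\ee(\eta_e)},
$$
where $\{\theta_e\}$ is the fractional part and $y^*$ is the point $Y_e=\eta_e$. Each $y_i^*$ lies within $1/2$ of $I$. This proves (a).

If the test function is supported close to $0$, the shifted lines in (\ref{eq:contours}) can be moved to infinity and contribute nothing. What remains is the integral against $\nu_{\{0\}}=\sum_{m\in\ZZ^j}\ee(\theta\cdot m)\delta_m$. This proves (b).

\subsubsection*{Step 2: real $t$}
Let $y$ be a point of the support of $\nu_\cF$ with $f(y)\ne0$. Its coordinates are at least $\sigma$ apart. A disc of radius $r\ge\sigma$ contains at most $2r+1$ coordinates from any one block. On each side of the real axis, the blocks which it meets, other than the innermost one, have total size at most $2r/\sigma$. So the disc contains at most $3(2r+1)+4r/\sigma\le13r/\sigma$ coordinates. Hence
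$$
\prod_{1\le l\le j,\ l\ne i}|y_i-y_l|\ge(\sigma/13)^{j-1}(j-1)!\ge e^{-n}(\sigma n/13)^{j-1}.
$$
Here we have used the inequality $q!\ge e^{-n}n^q$, which will be used again below. Moreover, if $|\im z|\ge\sigma\rho$, then
$$
\sum_{q\in\ZZ}|\phi(z+q)|\le(1+\pi\rho)(\sigma\rho)^{-2\gamma(n-j)}\le\sigma^{-2\gamma(n-j)}H .
$$
There are at most $(j+1)^{j+1}$ faces. Writing $b=2\gamma jn$ and $K=H^jn^{-\gamma j(j-1)}$, we obtain
$$
|\widetilde S(t)|\le c^bK\sigma^{-b}e^{4\pi\sigma\rho\|t\|}.
$$
Now choose $\sigma=(1+\rho\|t\|/b)^{-1}$. This gives
\begin{equation}\label{eq:real}
|\widetilde S(t)|\le c^bK(1+\rho\|t\|/b)^b\qquad(t\in\RR^j).
\end{equation}

\subsubsection*{Step 3: complex $t$}
For $t',t''\in\RR^j$, consider the function
$$
s\longmapsto\widetilde S(t'+st'')\Big(1+\frac\rho b\big(\|t'\|-\iota s\|t''\|\big)\Big)^{-b}
$$
on the upper half plane. By (a), it has exponential type at most $4\pi\rho\|t''\|$. By (\ref{eq:real}), it is bounded by $c^bK$ on $\RR$. The Phragm\'en-Lindel\"of principle, applied at $s=\iota$, gives
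$$
|\widetilde S(t)|\le c^bKe^{15\rho\|t\|}\qquad(t\in\CC^j).
$$
By Cauchy's inequalities, $|D^{\mathbf q}S(\theta)|\le c^bK(7\rho)^{|\mathbf q|}$ for every multi-index $\mathbf q$. The coefficient of $y^{\mathbf q}$ in $P$ has modulus at most $(14\rho)^{-|\mathbf q|}\max|P|$. Summing over $\mathbf q$ completes the proof. \qed

\section{The Dominant Term}\label{section:dominant}

Let $\Delta_\nu=|\Delta(1,\ldots,\nu)|=\prod_{i<\nu}i!$. For a set $a$ of $\nu\ge2$ integers $a_1<\cdots<a_\nu$, put $\delta(a)=|\Delta(a)|/\Delta_\nu$. This is the dimension of an irreducible representation of $SU(\nu)$. It equals $1$ precisely when $a$ is a {\em run}, that is, a set of consecutive integers. The argument for the first part of the next lemma is known (compare \cite{GLM}).

\begin{lemma}\label{lemma:dim}
{\em(i)} The sum $\sum\delta(a)^{-\gamma}$, taken over all such sets modulo translation, tends to $1$ as $\gamma\to\infty$, uniformly in $\nu$.

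{\em(ii)} There is a run $a^0$, having a point in common with $a$, such that
$$
\|a-a^0\|\le4\Big(1+\frac{2\diam a}\nu\Big)\log\delta(a).
$$
\end{lemma}

\pf With $t_i=a_{i+1}-a_i-1\ge0$, we have
\begin{equation}\label{eq:weyl}
\log\delta(a)=\sum_{q<l}\log\Big(1+\frac{t_q+\cdots+t_{l-1}}{l-q}\Big).
\end{equation}

(i) By concavity, this is at least $v\sum\log(1+t_i)$, where
$$
v=1+\tfrac12+\cdots+\tfrac1{\nu-1}\ge\max\{1,\log\nu\}.
$$
For $\gamma\ge2$ the sum is therefore at most $(\sum_{t\ge1}t^{-\gamma v})^{\nu-1}\le\exp(3\nu\,2^{-\gamma v})$.

(ii) Keep only the terms of (\ref{eq:weyl}) with $l-q\ge\nu/2$. The variable $t_i$ occurs in at least $\frac\nu4\min\{i,\nu-i\}$ of them. Since $\log(1+z)\ge z/(1+z)$, the right hand side of the required inequality is at least $\sum t_i\min\{i,\nu-i\}$. This sum equals $\|a-a^0\|$ when $a^0$ agrees with $a$ in position $\lceil\nu/2\rceil$. \qed

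\begin{proposition}\label{prop:dominant}
There are absolute constants $\Lambda$ and $g_1$ with the following property. Let $g\ge g_1$, and let $U$ be a symmetric, translation invariant holomorphic function on
$$
\Omega=\{y\in\CC^n\,|\,\diam y<\Lambda n\}
$$
such that $U(0)=0$ and $|\partial U/\partial y_i|\le\gamma/(100\Lambda)$ for all $i$. Then $\cR[e^U]\ne0$.
\end{proposition}

\pf We take $\Lambda=60A$, where $A$ is a large integer to be chosen. The constants $c$ will not depend on $A$. Put $u=e^U$, $m^0=(1,\ldots,n)$ and
$$
T=n!\,\Delta_n^{-2\gamma}\,|u(m^0)|.
$$
We shall show that $|\cR[u]|/T\to1$ as $\gamma\to\infty$, uniformly in all the other data. All estimates will be uniform for $\theta$ in the chamber.

\subsubsection*{Step 1: terms of high degree}
On $\Omega$ we have $|U|\le\gamma n^2/100$. Hence $T\ge c^{-\gamma n^2}n^{-\gamma n(n-1)}$, and the homogeneous parts of $u$ satisfy
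\begin{equation}\label{eq:hom}
|u_\ell(y)|\le e^{\gamma n^2/100}\Big(\frac{\diam y}{\Lambda n}\Big)^\ell.
\end{equation}
Put $y_n=0$ and apply Lemma \ref{lemma:bernoulli} with $j=n-1$, $I=\{0\}$ and $\rho=n$. Then $S=Z$ and $H\le9$, so
$$
|u_\ell(D)Z|\le c^{\gamma n^2}(2A)^{-\ell}\,T .
$$
Let $P$ be the sum of the $u_\ell$ with $\ell\le\gamma n^2/16$. It follows that
\begin{equation}\label{eq:tail}
|\cR[u]-\cR[P]|\le(cA^{-1/16})^{\gamma n^2}T .
\end{equation}
From (\ref{eq:hom}) we also get
\begin{equation}\label{eq:Pu}
|P/u-1|\le2e^{-\gamma n^2/50}\qquad\mbox{for }\diam y\le30An.
\end{equation}

\subsubsection*{Step 2: grouping the terms of $Z$}
Let $n_0=\lfloor n/2\rfloor+1$. Given distinct integers $m_1,\ldots,m_n$, take the shortest closed interval containing $n_0$ of them, and the leftmost one if there is a choice. Translate $m$ so that this interval is $[0,L]$, and put
$$
\rho=\max\{An,2L\},\qquad I=[-\rho,\rho]\cap\ZZ .
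$$
Let $a$ be the set of those $m_i$ which lie in $I$, and let $j<n/2$ be the number of the others.

Any interval which contains $n_0$ of the points meets $[0,L]$, so it lies in $[-\rho,\rho]$ if its length is at most $L$. Therefore $[0,L]$ is determined by $a$, and it does not change when the other $j$ points move freely in $\ZZ\setminus I$.

We group the terms of $Z$ according to the set $a$ and the labels of its points. Each $a$ has $n!/j!$ labellings. Each group is $\Delta(a)^{-2\gamma}$ times an exponential in $n-j$ of the $\theta_i$, times a series $S$ as in Lemma \ref{lemma:bernoulli} in the other $j$. (For $j=0$ we have $S=1$.)

An integer $z\notin I$ is at distance at least $|z|/2$ from the $n_0$ points in $[0,L]$. The product of its distances from the other points of $a$ is at least $(n-j-n_0)!$. Since $2\gamma n_0\ge\gamma n+1$, we obtain
$$
H\le c^{\gamma n}n^{-2\gamma(n-j)}(n/\rho)^{\gamma n}.
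$$
Note also that $(\Delta_n/\Delta_{n-j})^2\le n^{2j(n-j)+j(j-1)}$. By Lemma \ref{lemma:bernoulli}, the groups belonging to $a$ therefore contribute to $P(D)Z$ at most
\begin{equation}\label{eq:group}
T\,\delta(a)^{-2\gamma}\Big(\frac{cn}\rho\Big)^{\gamma jn}
\max_{y\in\CC^j,\ |y_i|\le14\rho}\frac{|P(a,y)|}{|u(m^0)|}.
\end{equation}

\subsubsection*{Step 3: the sets with $\rho>An$}
Here $\rho=2L$. By the minimality of $L$, each point of $a$ is at distance at least $\rho/4$ from at least $n/2-j$ other points of $a$. Its distances from any $q$ further points have product at least $2^{-q}q!$. Hence
$$
\delta(a)^2\ge c^{-n^2}(\rho/n)^{(n-j)(n/2-j)}.
$$
Since $n-j\ge n/2$, this gives
$$
\delta(a)^{-\gamma}(cn/\rho)^{\gamma jn}\le c^{\gamma n^2}(n/\rho)^{\gamma n^2/8}.
$$
By (\ref{eq:hom}), the maximum in (\ref{eq:group}) is at most $c^{\gamma n^2}(\rho/n)^{\gamma n^2/16}$. So (\ref{eq:group}) is at most
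\begin{equation}\label{eq:wide}
T\,\delta(a)^{-\gamma}(cA^{-1/16})^{\gamma n^2}.
\end{equation}

Up to a factor independent of $a$ and $\theta$, the same bound holds with $P$ replaced by any translation invariant polynomial of degree at most $\gamma n^2/16$. Only finitely many sets $a$ have $\rho=An$. Thus the grouped series and its derivatives up to this order converge uniformly on the chamber, and we may indeed apply $P(D)$ group by group.

\subsubsection*{Step 4: the sets with $\rho=An$}
By Lemma \ref{lemma:dim}(ii), $a$ can be moved to a run with total displacement at most $\Lambda\log\delta(a)$. We can extend this to a run of length $n$ by moving each $y_i$ through a distance at most $\Lambda n$. As $\Omega$ is convex,
$$
|U(a,y)-U(m^0)|\le\frac\gamma{100}\big(\log\delta(a)+jn\big).
$$
By (\ref{eq:Pu}), for large $\gamma$ the quantity (\ref{eq:group}) is at most
\begin{equation}\label{eq:narrow}
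2T\,\delta(a)^{-\gamma}(c/A)^{\gamma jn}.
\end{equation}

Now fix $A$ so that $cA^{-1/16}<1/2$ for the constants in (\ref{eq:tail}), (\ref{eq:wide}) and (\ref{eq:narrow}). Sum (\ref{eq:wide}) and (\ref{eq:narrow}) over all $j$ and $a$, omitting the run with $j=0$. By Lemma \ref{lemma:dim}(i), the result is $o(T)$ as $\gamma\to\infty$, uniformly in $n$. The same holds for (\ref{eq:tail}). As $\theta\to\zeta$, the contribution of the omitted run tends to
$$
n!\,\ee(\zeta\cdot m^0)\,\Delta_n^{-2\gamma}P(m^0).
$$
By (\ref{eq:Pu}), this has modulus $(1+o(1))T$. \qed

\section{Two zero-free regions}\label{section:zeros}

We first apply Proposition \ref{prop:dominant} to the polynomial $F$ of Theorem \ref{th:witten}.

\begin{theorem}\label{th:F}
There is an absolute constant $\Lambda_1$ such that, if $g\ge g_1$ and $|\chi|\le\gamma n$, then $F(w)\ne0$ whenever
$$
|w_j|\le(\Lambda_1n)^{1-j}\qquad\mbox{for all }j\ge2 .
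$$
\end{theorem}

\pf Put $R=\Lambda n$ and $r=\Lambda_1n$, with $\Lambda_1/\Lambda$ large. For $|x|\le20R$, we have $|W'-1|\le cR/r$ and $|W''|\le c/r$. So $W$ has an inverse $V$ on $|z|\le10R$, with $V(0)=0$ and $|V'-1|\le cR/r$.

For $y\in\Omega$, let $\bar y$ be the mean of its coordinates and put $z_i=2\pi\iota(y_i-\bar y)$, so that $|z_i|<7R$. By Rouch\'e's theorem, there is a unique $t$ with $|t|<R$ and $\sum V(z_i+t)=0$. It is holomorphic in $y$, and implicit differentiation gives $|\partial t/\partial y_i|\le c/n$. The functions $x_l=V(z_l+t)$ solve (\ref{eq:xy}) on $\Omega$, and
$$
\sum_l|\partial x_l/\partial y_i|\le c .
$$

Since $\sum x_l=0$, we have $u_W=e^U$, where
$$
U=\gamma\sum_{i,l}\log W[x_i,x_l]+\varepsilon\log\Big(\frac1n\sum_i\frac1{W'(x_i)}\Big)-\frac\chi n\sum_i\big(W(x_i)-x_i\big).
$$
All the logarithms are taken near $1$. The derivatives of the three terms with respect to $x_l$ are bounded by $c\gamma n/r$, $c\gamma/(nr)$ and $c\gamma R/r$ respectively. Hence $|\partial U/\partial y_i|\le c\gamma\Lambda/\Lambda_1$. For large $\Lambda_1$, the result follows from Proposition \ref{prop:dominant} and Theorem \ref{th:witten}. \qed
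\medskip

We turn now to $\tau$, regarded as a polynomial in complex variables.

\begin{proposition}\label{prop:tau}
Let $h=k+k'$. If $|q_j|\le(300h)^{1-j}$ for all $j\ge2$, then $\tau(1,q_2,q_3,\ldots)\ne0$.
\end{proposition}

\pf Put $\omega(z)=z+\sum_{j\ge2}(-1)^{j-1}q_jz^j/j$. Then $|\omega'-1|\le1/5$ for $|z|\le48h$. We shall transport a Pad\'e approximant of $e^z$ to one of $e^{\omega}$ by a conformal map.

Let $r_0(z)=\prod_{i=1}^{h-2}(1-z/z_i)^{e_i}$, with $e_i=\pm1$, be the Pad\'e approximant of $e^z$ of type $(k'-1,k-1)$. We use the following classical facts \cite{BG}. Its numerator and denominator are coprime and have exactly these degrees. They are proportional to the Laguerre polynomials $L_{k'-1}^{(1-h)}(z)$ and $L_{k-1}^{(1-h)}(-z)$. The function $r_0e^{-z}-1$ vanishes at $0$ to order exactly $h-1$.

By the three-term recurrence, the zeros of each Laguerre polynomial are the eigenvalues of a tridiagonal matrix with diagonal entries $2i+2-h$ and off-diagonal entries $\sqrt{i(i+1-h)}$. Hence $|z_i|\le2h$.

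Consider the holomorphic functions $\psi$ on $|z|<32h$ with $\psi(0)=0$ and $|\psi'-1|\le1/2$. They form a convex set, compact for locally uniform convergence. They satisfy $|\psi[z,z']-1|\le1/2$, so they are injective. Define
$$
\Psi(z)=z+\sum_ie_i\log\frac{\psi[z,z_i]}{\psi[0,z_i]}-\big(\omega(\psi(z))-\psi(z)\big).
$$
The derivative of $\psi[z,z_i]$ is $(\psi'(z)-\psi[z,z_i])/(z-z_i)$, which has modulus at most $1/(30h)$ by the maximum principle. Therefore
$$
|\Psi'-1|\le\frac1{15}+\frac3{10}<\frac12 .
$$
By the Schauder-Tychonoff theorem, the continuous map $\psi\mapsto\Psi$ has a fixed point. For this $\psi$, put $r_1(z)=\prod(1-z/\psi(z_i))^{e_i}$. The fixed point equation gives
$$
r_1(\psi(z))\,e^{-\omega(\psi(z))}=r_0(z)\,e^{-z}.
$$
Thus $r_1=P_1/Q_1$, with $P_1$, $Q_1$ coprime of degrees $k'-1$, $k-1$, and $Q_1e^\omega-P_1$ vanishes at $0$ to order exactly $h-1$.

Suppose now that $\tau(1,q_2,\ldots)=0$. By (\ref{eq:tau}), there are polynomials $P_2$ and $Q_2\ne0$, of degrees at most $k'-1$ and $k-1$, such that $Q_2e^\omega-P_2=O(z^h)$. The polynomial $P_2Q_1-P_1Q_2$ has degree at most $h-2$ and vanishes to order at least $h-1$, so it is zero. Hence $(P_2,Q_2)$ is a non-zero scalar multiple of $(P_1,Q_1)$. This contradicts the exact order of vanishing. \qed

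\section{Non-emptiness}\label{section:nonempty}

The number we want is a pairing between $F$ and $\tau$. To show that it is non-zero, we use the Grace-Walsh-Szeg\H{o} theorem \cite{RS} in the following form. Let $f$ be a symmetric polynomial of degree at most $1$ in each variable. If $f(z,\ldots,z)\ne0$ for $|z|\le a$, then $f\ne0$ on the polydisc $|z_i|\le a$.

\begin{lemma}\label{lemma:contract}
Let $f(w,q)=\sum f_{il}w^iq^l$ have degree at most $N$ in each variable. Suppose that $f\ne0$ for $|w|\le a$, $|q|\le b$, where $ab\ge4N$. Then $\sum_ii!\,f_{ii}\ne0$.
\end{lemma}

\pf Let $e_i$ be the elementary symmetric polynomials in $N$ variables. By the theorem just quoted,
$$
\sum_{i,l}f_{il}\binom Ni^{-1}\binom Nl^{-1}e_i(w_1,\ldots,w_N)\,e_l(q_1,\ldots,q_N)\ne0
$$
for $|w_s|\le a$, $|q_s|\le b$.

Next we use Asano's contraction \cite{A,R}. If $t_0+t_1w+t_2q+t_3wq$ has no zeros on our bidisc, then $t_0+t_3z\ne0$ for $|z|\le ab$. (Put $(w,q)=(ax,bx)$ and consider the product of the roots in $x$.) Applying this to each pair $(w_s,q_s)$, we find that
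$$
\sum_if_{ii}\binom Ni^{-2}e_i(z_1,\ldots,z_N)\ne0\qquad\mbox{for }|z_s|\le ab.
$$
Now take for the $z_s$ the zeros of the Laguerre polynomial $L_N$. They lie in $(0,4N)$ and satisfy $e_i(z_1,\ldots,z_N)=i!\binom Ni^2$. \qed

\begin{lemma}\label{lemma:borel}
If $\sum_{\ell=0}^Nb_\ell z^\ell/(N-\ell)!\ne0$ for $|z|\le8/N$, then $\sum b_\ell s^\ell\ne0$ for $|s|\le1$.
\end{lemma}

\pf The hypothesis is preserved when $b_\ell$ is replaced by $b_\ell s^\ell$, so we may take $s=1$. We can write
$$
\sum_\ell b_\ell\frac{t^{N-\ell}}{(N-\ell)!}=\frac{b_0}{N!}\prod_{i=1}^N(t-t_i),\qquad b_0\ne0,\quad|t_i|\le N/8 .
$$
Then
$$
\sum_\ell b_\ell=\frac{b_0}{N!}\int_0^\infty e^{-t}\prod_i(t-t_i)\,dt .
$$
By the Grace-Walsh-Szeg\H{o} theorem, it is enough to show that the right hand side is non-zero when all the $t_i$ equal some $z$ with $|z|\le N/8$. It is then $b_0\sum_{i\le N}(-z)^i/i!$. This sum differs from $e^{-z}$ by less than $(e/8)^N<e^{-N/8}\le|e^{-z}|$. \qed

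\begin{theorem}\label{th:main}
There is an absolute constant $\epsilon_1>0$ such that, if
$$
g\ge g_1,\qquad k,k'\ge1,\qquad kk'\le N,\qquad k+k'\le\epsilon_1n(g-1),
$$
then $\int\tau(p_1,p_2,\ldots)\,p_1^{N-kk'}$ and $\int p_1^N$ are non-zero and have the same sign.
\end{theorem}

\pf Let $h=k+k'$. Since $N\ge\frac34n^2\gamma$, we can choose $\epsilon_1\le1$ so that
\begin{equation}\label{eq:room}
N\ge32\cdot2400\,\Lambda_1nh .
\end{equation}
Also $|\chi|\le h\le\gamma n$, so Theorem \ref{th:F} applies.

Only $p_1,\ldots,p_h$ can occur in $\tau$. Write $\tau=\sum p_1^{kk'-\ell}\tau_\ell$, where $\tau_\ell$ is a polynomial of weight $\ell$ in $p_2,\ldots,p_h$, and put $b_\ell=\int\tau_\ell\,p_1^{N-\ell}$. The first integral in the statement is $\sum b_\ell$. The number $\tau_0$ is the reciprocal of the product of the hook lengths of a $k\times k'$ rectangle, so $b_0$ is a positive multiple of the second integral.

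Fix $z$ with $|z|\le8/N$ and consider the polynomial
$$
F(w_2,\ldots,w_h)\,\tau(1,z^2q_2,\ldots,z^hq_h).
$$
It has degree at most $N$ in each variable. By Theorem \ref{th:F} and Proposition \ref{prop:tau}, it has no zeros when
$$
|w_j|\le(\Lambda_1n)^{1-j},\qquad|q_j|\le(N/8)^j(300h)^{1-j}.
$$
By (\ref{eq:room}), the product of these two radii is
$$
\frac N8\Big(\frac N{2400\,\Lambda_1nh}\Big)^{j-1}\ge4N .
$$
We can therefore apply Lemma \ref{lemma:contract} to the pairs $(w_j,q_j)$ one after another. This gives
$$
0\ne\tau\Big(1,z^2\frac\partial{\partial w_2},\ldots,z^h\frac\partial{\partial w_h}\Big)F\,\Big|_{w=0}
=\sum_\ell z^\ell\int\tau_\ell\,e^{p_1}=\sum_\ell\frac{b_\ell z^\ell}{(N-\ell)!}.
$$
By Lemma \ref{lemma:borel}, the real polynomial $\sum b_\ell s^\ell$ has no zeros in $[0,1]$. The result follows on comparing $s=0$ with $s=1$. \qed

\begin{corollary}\label{cor:main}
Theorems A, B and C hold.
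\end{corollary}

\pf The case $n=1$ is \cite{K,KL}, and the case $k'\le0$ follows from Riemann-Roch. Otherwise we have $kk'\le N\le2n^2\gamma$, where we use the fixed determinant value of $N$ for Theorem C(b).

Under the hypotheses of Theorem A,
$$
\gamma\ge\lambda_0^2/2,\qquad k+k'\le\frac{2kk'}{\lambda_0n}\le\frac{4n\gamma}{\lambda_0}.
$$
Under those of Theorem B,
$$
k+k'\le|\chi|+2\sqrt{kk'}\le(\epsilon_0+3\gamma^{-1/2})\,n\gamma .
$$
So Theorem \ref{th:main} applies if $\lambda_0$ and $g_0$ are large enough and $\epsilon_0=\epsilon_1/2$. Lemma \ref{lemma:porteous} now supplies the semistable bundle.

If $\GCD(n,d)=1$, this bundle is stable, so $B(n,d,k)$ and $G_0(n,d,k)$ are non-empty. In this case $p_1$ is ample, so $\int p_1^N>0$. This proves Theorem C(a). \qed

\begin{thebibliography}{99}
\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~A.~Griffiths and J.~Harris, {\em Geometry of Algebraic Curves}, Vol.~I, Springer, 1985.
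\bibitem{A} T.~Asano, Theorems on the partition functions of the Heisenberg ferromagnets, {\em J. Phys. Soc. Japan} {\bf29} (1970).
\bibitem{BG} G.~A.~Baker and P.~Graves-Morris, {\em Pad\'e Approximants}, 2nd ed., Cambridge Univ. Press, 1996.
\bibitem{BV} A.~Boysal and M.~Vergne, Multiple Bernoulli series, an Euler-MacLaurin formula, and wall crossings, {\em Ann. Inst. Fourier} {\bf62} (2012).
\bibitem{BGMMN} S.~B.~Bradlow, O.~Garc\'{\i}a-Prada, V.~Mercat, V.~Mu\~noz and P.~E.~Newstead, On the geometry of moduli spaces of coherent systems on algebraic curves, {\em Internat. J. Math.} {\bf18} (2007), arXiv:math/0407523.
\bibitem{BGN} L.~Brambila-Paz, I.~Grzegorczyk and P.~E.~Newstead, Geography of Brill-Noether loci for small slopes, {\em J. Algebraic Geom.} {\bf6} (1997).
\bibitem{BMNO} L.~Brambila-Paz, V.~Mercat, P.~E.~Newstead and F.~Ongay, Nonemptiness of Brill-Noether loci, {\em Internat. J. Math.} {\bf11} (2000).
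\bibitem{BN} L.~Brambila-Paz and P.~E.~Newstead, New examples of twisted Brill-Noether loci II, arXiv:2601.11855.
\bibitem{GLM} R.~Guralnick, M.~Larsen and C.~Manack, Low degree representations of simple Lie groups, {\em Proc. Amer. Math. Soc.} {\bf140} (2012).
\bibitem{JK} L.~C.~Jeffrey and F.~C.~Kirwan, Intersection theory on moduli spaces of holomorphic bundles of arbitrary rank on a Riemann surface, {\em Ann. of Math.} {\bf148} (1998).
\bibitem{K} G.~Kempf, {\em Schubert methods with an application to algebraic curves}, Publ. Math. Centrum, Amsterdam, 1971.
\bibitem{KL} S.~L.~Kleiman and D.~Laksov, On the existence of special divisors, {\em Amer. J. Math.} {\bf94} (1972).
\bibitem{LNS} H.~Lange, P.~E.~Newstead and V.~Strehl, Nonemptiness of Brill-Noether loci in $M(2,L)$, {\em Internat. J. Math.} {\bf26} (2015).
\bibitem{LNZ} H.~Lange, P.~E.~Newstead and N.~Zhang, Nonemptiness of Brill-Noether loci in $M(2,K)$, {\em Comm. Algebra} {\bf44} (2016).
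\bibitem{Me} E.~Meinrenken, Witten's formulas for intersection pairings on moduli spaces of flat $G$-bundles, {\em Adv. Math.} {\bf197} (2005).
\bibitem{M} V.~Mercat, Le probl\`eme de Brill-Noether et le th\'eor\`eme de Teixidor, {\em Manuscripta Math.} {\bf98} (1999).
\bibitem{N1} P.~E.~Newstead, Existence of $\alpha$-stable coherent systems on algebraic curves, arXiv:1010.3278.
\bibitem{N2} P.~E.~Newstead, Higher rank Brill-Noether theory and coherent systems: open questions, {\em Proyecciones} {\bf41} (2022), arXiv:2108.08169.
\bibitem{RS} Q.~I.~Rahman and G.~Schmeisser, {\em Analytic Theory of Polynomials}, Oxford Univ. Press, 2002.
\bibitem{R} D.~Ruelle, Extension of the Lee-Yang circle theorem, {\em Phys. Rev. Lett.} {\bf26} (1971).
\bibitem{Sz} A.~Szenes, Iterated residues and multiple Bernoulli polynomials, {\em Internat. Math. Res. Notices} (1998).
\bibitem{T1} M.~Teixidor i Bigas, Brill-Noether theory for stable vector bundles, {\em Duke Math. J.} {\bf62} (1991).
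\bibitem{T2} M.~Teixidor i Bigas, Existence of coherent systems, arXiv:math/0606348.
\bibitem{TW} C.~Teleman and C.~T.~Woodward, The index formula for the moduli of $G$-bundles on a curve, {\em Ann. of Math.} {\bf170} (2009).
\bibitem{W} E.~Witten, Two dimensional gauge theories revisited, {\em J. Geom. Phys.} {\bf9} (1992).
\end{thebibliography}
\end{document}
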